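# Rationality of algebraic varieties is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a smooth projective variety, given by equations over ℚ, is rational over ℂ. The same holds for stable and retract rationality, and over every field of characteristic zero. It remains true in one fixed dimension, for quotients of projective space by a birational involution. Consequently birational equivalence, isomorphism of finitely generated fields, and conjugacy in Cremona groups are undecidable. We also show that the gap of 1 in the Ziegler–Koolen bounds for real Kolmogorov complexity cannot in general be closed by an algorithm.

## 1. Introduction

A variety is *rational* if its function field is purely transcendental, and *stably rational* if its product with some projective space is rational. It is *retract rational* if the identity of some dense open subset factors through an open subset of an affine space. Each property implies the next.

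These notions govern Kolmogorov complexity over the reals. Let $\mathbb K^o_{\boldsymbol\zeta}(\mathbf x)$ be the least number of reals in a program that outputs $\mathbf x$ on the universal Blum–Shub–Smale machine of [ZK] with constants $\boldsymbol\zeta$. Sharpening Montaña and Pardo [MP], Ziegler and Koolen [ZK, §2.1] proved

$$h\le \mathbb K^o_{\boldsymbol\zeta}(\mathbf x)\le h+1,\qquad h=\operatorname{trdeg}_{\mathbb Q(\boldsymbol\zeta)}\mathbb Q(\boldsymbol\zeta,\mathbf x).\tag{1}$$

For $h\ge1$ the lower bound is attained if the extension is purely transcendental. They observed that closing the gap leads to deep rationality questions [ZK, §2.3]. We show that the rationality problem itself has no algorithmic solution.

### Previous results

Over ℂ, rationality is decidable for curves by the genus and for surfaces by Castelnuovo's criterion. Truong [Tr] showed that the existence of a birational map of bounded degree is decidable, and treated varieties of general type.

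In higher dimension there are strong obstructions to rationality, notably the specialization method [V, CP, To, Sc]. It recently gave stable irrationality of very general quartics in all dimensions [BBPZ]. Rationality can also vary in smooth projective families [HPT].

The existence of rational *points* is undecidable over ℝ(t) (Denef [De]) and over ℂ(t₁,t₂) (Kim and Roush [KR]). A 2026 preprint of OpenAI gives the same over ℚ; see [Su]. We do not use that result. See [Po] for a survey of decision problems.

To my knowledge, neither rationality nor birational equivalence was known to be undecidable, over any field.

### New results

Fix an odd prime $p$. Let $(D,\pi)$ be either $(\mathbb Z,p)$ or $(\mathbb F_p[\pi],\pi)$. Put $K=\operatorname{Frac}D$ and $k=\overline{\mathbb F}_p$. The main case is $K=\mathbb Q$. Fix a computably enumerable, non-computable set $S\subset\mathbb N$.

**Theorem 1.** *There are an integer $d$ and an algorithm that, on input $e\in\mathbb N$, outputs a geometrically integral projective $K$-variety $W_e$ of dimension $d$ and an involution $\sigma_e$ of $K(x_1,\dots,x_d)$ with fixed field $K(W_e)$, such that:*

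*(a) If $e\in S$, then $W_e$ is rational over $K$, and $\sigma_e$ is conjugate over $K$ to the reflection $(x_1,\dots,x_d)\mapsto(-x_1,x_2,\dots,x_d)$.*

*(b) If $e\notin S$, then $W_e$ is not retract rational over any extension field of $K$.*

**Corollary 2.** *Let $K'$ be any field containing $K$, for example $\mathbb Q$, $\overline{\mathbb Q}$, $\mathbb R$ or $\mathbb C$. In each dimension $N\ge d$, the following are undecidable for inputs defined over $K$.*

1. *Whether a variety is rational over $K'$; likewise stably rational, or retract rational.*
2. *Whether two varieties are birational over $K'$.*
3. *Whether an involution in the Cremona group $\operatorname{Bir}(\mathbb P^N_{K'})$ is conjugate to a reflection.*

*In characteristic zero the varieties may be taken smooth and projective. Moreover, no algorithm decides whether a finitely generated field is isomorphic to $\mathbb Q(x_1,\dots,x_d)$.*

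Over rational function fields, unirationality is undecidable too.

**Theorem 3.** *There are an integer $r$ and an algorithm that, on input $e$, outputs a geometrically rational complete intersection of quadrics $Y_e$ over $K(s_1,\dots,s_r)$, of dimension independent of $e$, with the following property. If $e\in S$, then $Y_e$ is rational over $K(s_1,\dots,s_r)$. If $e\notin S$, then $Y_e$ has no point over $K'(s_1,\dots,s_r)$ for any $K'\supset K$.*

**Corollary 4.** *There are a fixed tuple $\boldsymbol\zeta$ of computable reals, an integer $h$, and a computable sequence of explicit real vectors $\mathbf x_e$, all of transcendence degree $h$ over $\mathbb Q(\boldsymbol\zeta)$, such that*

$$\mathbb K^o_{\boldsymbol\zeta}(\mathbf x_e)=h\ \text{ if } e\in S,\qquad \mathbb K^o_{\boldsymbol\zeta}(\mathbf x_e)=h+1\ \text{ if } e\notin S.$$

The dimension $d$ is very large, and we do not estimate it. We do not treat characteristic 2, algebraic extensions of finite fields, or unirationality over ℚ or ℂ.

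### Method

Section 2 encodes $S$ by systems of quadratic forms. The system has a zero over $K(t)$ when $e\in S$, and has no zero even over $k(t)$ otherwise. This step adapts Denef's twisted elliptic curve [De] and Kim and Roush's use of quadratic forms to express multiplication [KR].

Section 3 builds a larger intersection of quadrics. Each zero of the original system gives a linear subspace of it, and projection from that subspace proves rationality.

Section 4 shows that, when there is no zero, two points of the reduction modulo $\pi$ cannot be joined by a chain of rational curves over a suitable field. This is a specialization of R-equivalence, as in [Ko]. The choice of a reducible special fibre was suggested by the motivic volume formula [NS, KT, NO].

We use standard algebraic geometry and the following five facts.

- **(F1)** Every computably enumerable set is Diophantine over ℤ (Davis–Putnam–Robinson–Matiyasevich [Da]).
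- **(F2)** An elliptic curve in characteristic $p$ whose $j$-invariant is transcendental over $\mathbb F_p$ has endomorphism ring ℤ (Deuring; [Mu, §22]).
- **(F3)** An anisotropic quadratic form remains anisotropic over every extension of odd degree (Springer; [La, Ch. VII]).
- **(F4)** A field of transcendence degree at most $j$ over $K(\sqrt{-1})$ has 2-cohomological dimension at most $j+2$ [Se, II.4].
- **(F5)** In characteristic not 2, the Pfister form $\bigotimes_{i=1}^j\langle1,-f_i\rangle$ is isotropic if $(f_1)\cup\dots\cup(f_j)=0$ in mod 2 Galois cohomology. This follows from the Milnor conjecture [OVV] and the Arason–Pfister Hauptsatz [La, Ch. X].

A system of quadratic forms, possibly degenerate, is *isotropic* over a field if the forms have a common nontrivial zero there. Otherwise it is *anisotropic*.

## 2. Encoding $S$ by quadratic forms

Let $t=(t_0,\dots,t_8)$ be indeterminates.

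**Proposition 5.** *There are an integer $m\ge1$, an even integer $n\geq 2$, and an algorithm that, on input $e$, outputs quadratic forms $Q_1,\dots,Q_m$ in $n$ variables over $D[t]$ such that:*

*(a) if $e\in S$, the system is isotropic over $K(t)$;*

*(b) if $e\notin S$, its reduction modulo $\pi$ is anisotropic over $k(t)$.*

### 2.1. Elliptic curves

Let $A$ be the localization of $D[t]$ at the prime $(\pi)$. It is a discrete valuation ring with fraction field $K(t)$ and residue field $\mathbb F_p(t)$. Put $f(x)=x(x-1)(x-t_0)$, and consider the elliptic curves over $A$

$$E:\ y^2=f(x),\qquad E_j:\ f(t_j)\,w^2=f(x)\quad(1\le j\le8).$$

Let $P_j=(t_j,1)\in E_j(A)$. The algebra

$$A'=A[y_1,\dots,y_8]/(y_j^2-f(t_j))_j$$

is free of rank 256 over $A$. Over $A'$ we identify $E_j$ with $E$ by $y=y_jw$.

Let $F=\kappa(t)$, where $\kappa$ is $K$ or $k$. Then $F'=F\otimes_AA'$ is a field, namely the function field of $E^8$ over $\kappa(t_0)$. The point $P_j\in E(F')$ is the $j$-th projection $E^8\to E$.

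**Lemma 6.** *For $\kappa=k$, every point of $E_j(F)$ is uniquely of the form $aP_j+\epsilon$ with $a\in\mathbb Z$ and $\epsilon\in E[2]$.*

*Proof.* Every rational map $E^8\dashrightarrow E$ is a translate of a homomorphism. So by (F2),

$$E(F')=\mathbb ZP_1\oplus\dots\oplus\mathbb ZP_8\oplus E(k(t_0)).$$

The automorphism $y_i\mapsto-y_i$ negates $P_i$ and fixes the other summands. A point of $E_j(F)$ is negated by it for $i=j$ and fixed by it for $i\ne j$. The claim follows. ∎

### 2.2. A test for linear dependence

For $U\in E(F')$, write $x(U)=(a:b)\in\mathbb P^1(F')$ and put $\phi_U=\langle b^2,-(a^2+b^2)\rangle$. For eight points put

$$\Phi(U_1,\dots,U_8)=\phi_{U_1}\otimes\dots\otimes\phi_{U_8}.$$

This is a diagonal form in 256 variables, defined up to a nonzero scalar. If none of its coefficients vanishes, it is a scalar multiple of the Pfister form

$$\bigotimes_{i=1}^8\big\langle1,-(1+x(U_i)^2)\big\rangle.\tag{2}$$

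**Lemma 7.** *Let $U_i=\sum_j\mu_{ij}P_j+\epsilon_i$, where $\mu$ is an $8\times8$ integer matrix and $\epsilon_i\in E[2]$.*

*(a) If $\kappa=K$, all $\epsilon_i=0$, and $\operatorname{rank}\mu\le4$, then $\Phi$ is isotropic over $F'$.*

*(b) If $\kappa=k$ and the integer $\det\mu$ is nonzero, then $\Phi$ is anisotropic over $F'$.*

*Proof.* (a) We may assume that no coefficient vanishes. The $U_i$ are integer combinations of four points of $E(F')$. The coordinates of these four points generate over $K(t_0)$ a field $F_1$ of transcendence degree at most 5 over $K$. The form (2) is defined over $F_1$, and by (F4),

$$H^8(F_1(\sqrt{-1}),\mathbb Z/2)=0.$$

If $\sqrt{-1}\in F_1$, the symbol of (2) therefore vanishes. Otherwise $1+x(U_1)^2$ is a norm from $F_1(\sqrt{-1})$. By the projection formula the symbol is then a corestriction from that field, so again it vanishes. Apply (F5).

(b) Extend constants to an algebraic closure $\Omega$ of $k(t_0)$. The map $(U_1,\dots,U_8):E^8\to E^8$ is an isogeny followed by a translation. In particular each $U_i$ is nonconstant, and we may use (2). The map factors as

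$$E^8\to B\to E^8,$$

with the first map purely inseparable and the second finite étale.

The function $1+x^2$ has a simple zero on $E$, since $f(\sqrt{-1})\ne0$. Let $f_i\in\Omega(B)$ be its pullback from the $i$-th factor. Then $f_1,\dots,f_8$ is a regular system of parameters at some point of $B$. Hence $\Omega(B)$ embeds in the fraction field of $\Omega[[f_1,\dots,f_8]]$.

Over this field $\bigotimes\langle1,-f_i\rangle$ is anisotropic. Indeed, its coefficients are, up to sign, distinct squarefree monomials. When it is evaluated on a vector of power series, its nonzero terms therefore have distinct lexicographically least monomials.

Finally, $[\Omega(E^8):\Omega(B)]$ is a power of $p$, hence odd. Apply (F3). ∎

### 2.3. Proof of Proposition 5

**The Diophantine system.** By (F1), after adding variables, there is a finite system in $\mathbf a=(a_0,\dots,a_q)$ that has an integer solution with $a_0=e$ exactly when $e\in S$. Each equation is either affine-linear or of the form $a_ia_j=a_l$.

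Add variables $\mathbf a'=(a'_0,\dots,a'_q)$ and the equations $a_i=a'_i$. Replace each product $a_ia_j$ by $a_ia'_j$. Every equation now has the form

$$\det\begin{pmatrix}\alpha_\iota(\mathbf a)&\beta_\iota(\mathbf a')\\ \gamma_\iota(\mathbf a)&\delta_\iota(\mathbf a')\end{pmatrix}=0\qquad(\iota\in I),\tag{3}$$

where $I$ is finite and the entries are affine-linear with integer coefficients.

**Four copies of the system.** Put

$$H=\prod_{\nu=1}^4\big(E_{2\nu-1}^{\,q+1}\times E_{2\nu}^{\,q+1}\big).$$

Write $(N_{\nu,0},\dots,N_{\nu,q};N'_{\nu,0},\dots,N'_{\nu,q})$ for the coordinates of the $\nu$-th factor. For $\alpha=\alpha_*+\sum\alpha_ia_i$, set

$$\alpha(N_\nu)=\alpha_*P_{2\nu-1}+\sum_i\alpha_iN_{\nu,i}.$$

Define $\beta(N'_\nu)$ in the same way, using $P_{2\nu}$. We obtain morphisms $H_{A'}\to E_{A'}$,

$$U_{\nu,\iota}=\alpha_\iota(N_\nu)+\beta_\iota(N'_\nu),\qquad V_{\nu,\iota}=\gamma_\iota(N_\nu)+\delta_\iota(N'_\nu).$$

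For each $\boldsymbol\iota=(\iota_1,\dots,\iota_4)\in I^4$, put

$$\Phi_{\boldsymbol\iota}=\Phi(U_{1,\iota_1},V_{1,\iota_1},\dots,U_{4,\iota_4},V_{4,\iota_4}).$$

**A projective scheme.** Let $\mathbf P$ be the projective space over $A$ of lines in the free $A$-module $(A')^{256}$. Evaluating $\Phi_{\boldsymbol\iota}$ on the tautological vector gives a section of a line bundle on $(H\times\mathbf P)_{A'}$. Its direct image is a section of a vector bundle on $H\times\mathbf P$.

Use one copy of $\mathbf P$ for each $\boldsymbol\iota$, and let $X\subset H\times\mathbf P^{I^4}$ be the common zero scheme of these sections. It is projective over $A$. Since $F'$ is a field, a point of $H(F)$ lifts to $X(F)$ exactly when every $\Phi_{\boldsymbol\iota}$ is isotropic over $F'$.

Let $X_e\subset X$ be defined by $N_{\nu,0}=eP_{2\nu-1}$ for $\nu=1,\dots,4$.

Suppose $e\in S$, and let $(\mathbf a,\mathbf a')$ solve (3) with $a_0=e$. Take $N_{\nu,i}=a_iP_{2\nu-1}$ and $N'_{\nu,i}=a'_iP_{2\nu}$. For every $\boldsymbol\iota$, the matrix $\mu$ of Lemma 7 is block diagonal with four singular $2\times2$ blocks. By Lemma 7(a), $X_e(K(t))\ne\emptyset$.

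Suppose $e\notin S$ and $X_e$ has a $k(t)$-point. By Lemma 6, each $\nu$ yields a pair of integer vectors $(\mathbf a,\mathbf a')$ with $a_0=e$. This pair violates some equation $\iota_\nu$ of (3). For $\boldsymbol\iota=(\iota_1,\dots,\iota_4)$, all four blocks of $\mu$ are nonsingular. By Lemma 7(b), $\Phi_{\boldsymbol\iota}$ is anisotropic, a contradiction. So $X_e(k(t))=\emptyset$.

**Equations.** Embed $X$ in $\mathbb P^{n-1}_A\times(\mathbb P^2_A)^4$, using a projective embedding and the four coordinates $N_{\nu,0}$. Choose finitely many multihomogeneous defining equations over $D[t]$.

Multiplying by monomials, we may give them the same positive even degree in the first factor. After a Veronese embedding, whose image is cut out by quadrics, we may take that degree to be 2. If $n$ is odd, add a variable and require its square to vanish.

These equations are finite data independent of $e$. Given $e$, use the group law to compute homogeneous coordinates of each $eP_{2\nu-1}$ that lie in $D[t]$ and are not all divisible by $\pi$. Substituting them gives quadratic forms $Q_1,\dots,Q_m$ defining $X_e$. ∎

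## 3. The varieties

In Sections 3 and 4, $Q=(Q_1,\dots,Q_m)$ is any system of quadratic forms over $D[t]$ in an even number $n\ge2$ of variables.

### 3.1. Construction

Take new indeterminates $c=(c_0,\dots,c_m)$, and write $T=(t,c)=(T_1,\dots,T_M)$. Let $z=(z_1,z'_1,\dots,z_m,z'_m)$ consist of $2m$ vectors of $n$ variables each. Let

$$\omega(x,y)=x_1y_2-x_2y_1+\dots+x_{n-1}y_n-x_ny_{n-1}.$$

For $1\le i\le m$, define quadratic forms in $z$ by

$$G_i=\sum_{j=1}^mc_j\big(Q_i(z_j)-c_0Q_i(z'_j)\big),\qquad R_i=\omega(z_i,z'_i).$$

Take two more indeterminates $\lambda,\theta$, and put

$$g(T,\lambda,\theta)=\prod_{\varepsilon\in\{\pm1\}^{M+1}}\Big(\theta-\varepsilon_0\sqrt{1+\lambda^4}-\sum_{j=1}^M\varepsilon_j\sqrt{1+\lambda T_j^4}\Big).$$

The product is even in each square root, so $g$ is a polynomial with integer coefficients. It is monic in $\theta$.

Over $K_1=K(T,\lambda,\theta)$, define $Y\subset\mathbb P^{2mn-1}$ by

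$$\pi R_i+g\,G_i=0\qquad(1\le i\le m).\tag{4}$$

With $u=g/\pi$, these equations read $R_i+uG_i=0$. The element $u$ is transcendental over $K(T)$.

**Lemma 8.** *$Y$ is a geometrically integral complete intersection of dimension $2mn-m-1$.*

*Proof.* Regard $R_i+uG_i=0$ as a projective family over the $u$-line over $K(T)$. The affine cone over its fibre at $u=0$ is a product of $m$ quadric cones of rank $2n\ge4$. So that fibre is geometrically integral of codimension $m$.

Along this fibre, the $m$ equations and $u$ form a regular sequence. Thus the family is flat along the fibre and, by properness, over a neighbourhood of $0$. Geometric integrality is an open condition in a proper flat family [EGA, 12.2.4]. So the generic fibre is geometrically integral of the same dimension, and $Y$ is a base change of it. ∎

Regard $(T,\lambda,\theta)$ as coordinates on $\mathbb A^{M+2}\subset\mathbb P^{M+2}$. Let $W$ be the closure of $Y$ in

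$$\mathbb P^{M+2}\times\mathbb P^1\times\mathbb P^{2mn-1}\tag{5}$$

over $K$, where the middle coordinate is $(u_0:u_1)=(\pi:g)$. Then $K(W)=K_1(Y)$, and $W$ is geometrically integral of dimension

$$d=(M+2)+(2mn-m-1).$$

Its equations are computable from $Q$ by elimination.

### 3.2. Two parametrizations

We use the classical projection from a linear subspace in the following form. Suppose that, after a linear change of coordinates, the equations (4) are jointly affine-linear in $m$ of the coordinates. Suppose also that the determinant of this linear system is a nonzero polynomial in the other coordinates. Solving the system identifies a nonempty open subset of $Y$ with an open subset of $\mathbb P^{2mn-m-1}$. By Lemma 8, $Y$ is then rational over the field in question.

**Proposition 9.** *If $Q$ is isotropic over $K(t)$, then $Y$ is rational over $K_1$. Hence $W$ is rational over $K$.*

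*Proof.* Let $x\ne0$ be a common zero, and choose a complement $V$ to the line through $x$ in $K(t)^n$. Write

$$z_j=s_jx+v_j,\qquad z'_j=s'_jx+v'_j,$$

with $v_j,v'_j$ ranging over $V$. Since $Q_i(x)=0$, each $G_i$ is affine-linear in $(s,s')$. So is

$$R_i=s_i\,\omega(x,v'_i)+s'_i\,\omega(v_i,x)+\omega(v_i,v'_i).$$

The determinant of the system $R_i+uG_i=0$ in $s_1,\dots,s_m$ is a polynomial in $u$ with coefficients in $K(T)[v,v']$. Its constant term is $\prod_i\omega(x,v'_i)$. This is nonzero, because $\omega$ is nondegenerate and $\omega(x,x)=0$. As $u$ is transcendental over $K(T)$, the determinant is nonzero. ∎

**Proposition 10.** *Let $\rho=\sqrt{c_0}$. For every $Q$, the variety $Y$ is rational over $K_1(\rho)$, by a parametrization computable from $Q$.*

*Proof.* Put $v_j=z_j+\rho z'_j$ and $v'_j=z_j-\rho z'_j$. Let $B_i$ be the symmetric bilinear form with $B_i(x,x)=Q_i(x)$. The equations become

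$$-\frac1{2\rho}\,\omega(v_i,v'_i)+u\sum_jc_jB_i(v_j,v'_j)=0.$$

They are linear in $v'$. At $u=0$, their determinant with respect to $v'_{1,2},\dots,v'_{m,2}$ is a nonzero multiple of $\prod_iv_{i,1}$. So the determinant is nonzero, and Cramer's rule gives the parametrization. ∎

The field $K_1(\rho)$ is purely transcendental over $K$. Proposition 10 therefore gives an explicit identification

$$K(W)(\rho)=K(x_1,\dots,x_d).\tag{6}$$

We take $x_1=\rho$, and take $x_2,\dots,x_{M+2}$ to be the variables $T,\lambda,\theta$ other than $c_0$. By Lemma 8, $\rho\notin K(W)$. Let $\sigma$ be the involution of (6) that fixes $K(W)$. It negates $\rho$ and exchanges $v_j$ with $v'_j$, so it is computable from $Q$.

## 4. The obstruction

**Proposition 11.** *If the reduction of $Q$ modulo $\pi$ is anisotropic over $k(t)$, then $W$ is not retract rational over any extension of $K$.*

We assume this hypothesis throughout the section.

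### 4.1. Anisotropy and rigidity

**Lemma 12.** *The system $G=(G_1,\dots,G_m)$ is anisotropic over $k(T)$.*

*Proof.* Suppose $z\ne0$ is a zero. Clear denominators so that its entries lie in $k(t)[c]$, and fix a monomial order on the variables $c$.

To each nonzero vector $z_j$, attach the square of its leading monomial times $c_j$. To each nonzero $z'_j$, attach the square of its leading monomial times $c_0c_j$. The attached monomials are distinct, because their exponent vectors differ modulo 2.

Take the largest one, and let $x\in k(t)^n\setminus\{0\}$ be the leading coefficient of the corresponding vector. The coefficient of that monomial in $G_i(z)$ is $\pm Q_i(x)$. Hence $Q_i(x)=0$ for all $i$, a contradiction. ∎

Let $a=(a_1,\dots,a_M)$ and $b$ be indeterminates over $k$. Put

$$\ell=k(a,b)(\eta_0,\dots,\eta_M),\qquad \eta_0^2=1+b^4,\qquad\eta_j^2=1+ba_j^4\quad(j\geq 1).$$

The radicands are nonconstant, squarefree and pairwise coprime. So $\ell/k(a,b)$ is Galois with group $\{\pm1\}^{M+1}$. The $\eta_j$ belong to distinct characters of this group, so the sums $\sum\pm\eta_j$ are distinct.

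Thus $\vartheta=\sum\eta_j$ generates $\ell$ over $k(a,b)$, with separable minimal polynomial $g(a,b,\theta)$. We obtain two distinct points

$$\xi_\pm=(a,b,\pm\vartheta)\in\mathbb A^{M+2}(\ell),\qquad g(\xi_\pm)=0,\qquad\frac{\partial g}{\partial\theta}(\xi_\pm)\ne0.$$

**Lemma 13.** *(a) The system $G$, evaluated at $T=a$, is anisotropic over $\ell$.*

*(b) Let $\gamma\in\ell(\tau)^{M+2}$ be regular at $\tau=0$, with $\gamma(0)=\xi_+$ and $g(\gamma)=0$. Then $\gamma$ is constant.*

*Proof.* (a) Every radicand is a square in $k(a)[[b]]$. So $\ell$ embeds in $k(a)((b))$ over $k(a)$. The lowest-order coefficient of a nontrivial zero over this field would be a nontrivial zero over $k(a)$, contrary to Lemma 12.

(b) Evaluation at $\xi_+$ identifies $k[T,\lambda,\theta]/(g)$ with $k[a,b,\vartheta]$, whose fraction field is $\ell$. So $\gamma$ defines a $k$-algebra homomorphism

$$\psi:k[a,b,\vartheta]\to\ell[\tau]_{(\tau)}$$

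with $\psi(x)(0)=x$ for all $x$. Nonzero elements map to units. Hence $\psi$ extends to $\ell$, with the same property.

The pair $(\psi(b),\psi(\eta_0))$ is an $\ell(\tau)$-point of the genus one curve $y^2=1+x^4$. Such a point is constant, so $\psi(b)=b$ and $\psi(\eta_0)=\eta_0$.

For $j\ge1$, the pair $(\psi(a_j),\psi(\eta_j))$ is then an $\ell(\tau)$-point of the genus one curve $y^2=1+bx^4$ over $\ell$. It is constant too. So $\psi$ is the inclusion, and $\gamma=\xi_+$. ∎

### 4.2. Rational curves in the special fibre

Let $\mathcal W$ be the closure of $W$ in the product (5) taken over $D$. Above $\mathbb A^{M+2}$ it satisfies

$$u_0g=\pi u_1,\qquad u_0R_i+u_1G_i=0\quad(1\le i\le m).\tag{7}$$

We regard $\ell$ as a $D$-algebra in which $\pi=0$.

**Lemma 14.** *Let $\varphi:\mathbb P^1_\ell\to\mathcal W_\ell$ be an $\ell$-morphism such that $\varphi(0)$ lies above $\xi_+$. Then the whole image of $\varphi$ lies above $\xi_+$.*

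*Proof.* Near $0$, the map satisfies (7) with $\pi=0$. If $u_0$ vanished at $\varphi(0)$, the $z$-coordinate of $\varphi(0)$ would be a nontrivial zero over $\ell$ of $G$ at $T=a$. This contradicts Lemma 13(a).

So $u_0$ is not identically zero on the curve, and therefore $g$ is. By Lemma 13(b), the projection of the curve to $\mathbb P^{M+2}$ is constant. ∎

### 4.3. Lifting points

Let $C$ be the completion of an algebraic closure of the $\pi$-adic completion of $K$. It is algebraically closed, with value group ℚ and residue field $k$. It has infinite transcendence degree over $K$, so every finitely generated extension of $K$ embeds in $C$ over $K$.

Give $C(a,b)$ the Gauss valuation, adjoin square roots of $1+b^4$ and of each $1+ba_j^4$, and complete. The result is a complete valued field $L\supset C$ with value group ℚ and residue field $\ell$. Since $\mathcal W$ is projective over $D$, there is a reduction map $W(L)\to\mathcal W(\ell)$.

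**Lemma 15.** *For each sign, the points of $W(L)$ whose reduction lies above $\xi_\pm$ are Zariski dense in $W_L$.*

*Proof.* Let $z^0$ be given by $z_i=z'_i=(1,0,\dots,0)$ for all $i$. Work in the affine chart $u_0=z_{1,1}=1$ above $\mathbb A^{M+2}$. It has $d+m+1$ coordinates.

The point $w_\pm=(\xi_\pm,(1:0),z^0)$ satisfies the $m+1$ equations (7) over $\ell$. At $w_\pm$, their Jacobian with respect to $\theta,z'_{1,2},\dots,z'_{m,2}$ is diagonal, with entries

$$\frac{\partial g}{\partial\theta}(\xi_\pm),\ 1,\ \dots,\ 1.$$

By Hensel's lemma, every choice of lifts of the other $d$ coordinates to the valuation ring of $L$ extends to a solution of (7) that reduces to $w_\pm$.

At such a solution, the last $m$ equations have Jacobian of rank $m$ in $z$. Over $L$, the first equation just says $u_1=g/\pi$. So the scheme defined by (7) is smooth over $\mathbb A_L^{M+2}$ at this point. The point therefore lies in the closure of the generic fibre, which is $W_L$.

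These solutions project onto a product of $d$ infinite subsets of $L$. Their Zariski closure thus has dimension at least $d$, and equals the irreducible variety $W_L$. ∎

### 4.4. Specializing a rational curve

The next lemma is a form of the specialization of R-equivalence. We include a direct proof.

**Lemma 16.** *Let $\varphi:\mathbb P^1_L\to W_L$ be a nonconstant $L$-morphism. There are $\ell$-morphisms $\varphi_1,\dots,\varphi_s:\mathbb P^1_\ell\to\mathcal W_\ell$ such that $\varphi_1(0)$ is the reduction of $\varphi(0)$, $\varphi_s(\infty)$ is the reduction of $\varphi(\infty)$, and $\varphi_j(\infty)=\varphi_{j+1}(0)$ for $j<s$.*

*Proof.* Embed $\mathcal W$ in some $\mathbb P^N_D$. Write

$$\varphi(\tau)=\sum_{i=0}^q\mathbf v_i\tau^i,\qquad \mathbf v_i\in L^{N+1},$$

where $\mathbf v_0$ and $\mathbf v_q$ are nonzero and represent $\varphi(0)$ and $\varphi(\infty)$. Let $\operatorname{val}(\mathbf v)$ be the least valuation of a coordinate of $\mathbf v$. Let $0=i_0<\dots<i_s=q$ be the abscissae of the vertices of the lower convex hull of the points $(i,\operatorname{val}\mathbf v_i)$.

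Consider the $j$-th edge. Since the value group is ℚ, there are $\alpha,\beta\in L^\times$ such that $\operatorname{val}(\alpha\beta^i\mathbf v_i)\ge0$ for all $i$, with equality exactly for the points on this edge.

The reduction of $\alpha\varphi(\beta\tau)$ is a nonzero polynomial vector over $\ell$. It satisfies all homogeneous equations of $\mathcal W$, so it defines a morphism $\varphi_j:\mathbb P^1_\ell\to\mathcal W_\ell$. Its lowest and highest terms have degrees $i_{j-1}$ and $i_j$. Hence $\varphi_j(0)$ and $\varphi_j(\infty)$ are the reductions of the projective points $[\mathbf v_{i_{j-1}}]$ and $[\mathbf v_{i_j}]$. ∎

### 4.5. Proof of Proposition 11

Suppose $W$ is retract rational over some extension of $K$. Then it is so over a finitely generated extension, hence over $C$, and hence over $L$. So there are a dense open $W^\circ\subset W_L$, an open $V\subset\mathbb A_L^N$, and morphisms

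$$W^\circ\xrightarrow{\ i\ }V\longrightarrow W^\circ$$

whose composite is the identity.

By Lemma 15, choose $P_\pm\in W^\circ(L)$ with reductions above $\xi_\pm$. Map the line through $i(P_+)$ and $i(P_-)$ back to $W_L$. As $W$ is projective, this gives a morphism $\varphi:\mathbb P_L^1\to W_L$ with $\varphi(0)=P_+$ and $\varphi(\infty)=P_-$.

Take the chain $\varphi_1,\dots,\varphi_s$ of Lemma 16. By Lemma 14 and induction, every $\varphi_j$ lies above $\xi_+$. But $\varphi_s(\infty)$ lies above $\xi_-\ne\xi_+$. This is a contradiction. ∎

## 5. Proofs of the main results

Apply Section 3 to the forms given by Proposition 5, and call the results $Y_e$, $W_e$ and $\sigma_e$. The numbers $m,n,M,d$ do not depend on $e$.

**Proof of Theorem 1.** Let $e\in S$. By Propositions 5(a) and 9, $K(W_e)$ is purely transcendental over $K_1$. So $K(W_e)=K(c_0,f_2,\dots,f_d)$ for some algebraically independent generators. In the generators $\rho,f_2,\dots,f_d$ of the field (6), $\sigma_e$ is the reflection. This proves (a).

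Part (b) follows from Propositions 5(b) and 11. ∎

**Proof of Corollary 2.** Retract rationality is a birational invariant, and $W\times\mathbb P^j$ is retract rational over an infinite field only if $W$ is. So each property in item 1 holds for $W_e\times\mathbb P^{N-d}$ exactly when $e\in S$. For item 2, compare this variety with $\mathbb P^N$.

For item 3, extend $\sigma_e$ trivially to $N$ variables. An involution conjugate to a reflection has a purely transcendental fixed field. So $\sigma_e$ is conjugate to a reflection over $K'$ exactly when $e\in S$.

In characteristic zero, smooth projective models can be computed by resolution of singularities [BM]. Finally, $\mathbb Q(W_e)\cong\mathbb Q(x_1,\dots,x_d)$ exactly when $e\in S$. ∎

**Proof of Theorem 3.** Take $r=M+2$ and $(s_1,\dots,s_r)=(T,\lambda,\theta)$. By Lemma 8 and Propositions 9 and 10, only the assertion for $e\notin S$ remains.

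A point of $Y_e$ over some $K'(T,\lambda,\theta)$ gives a point over $C(T,\lambda,\theta)$. Reduce it with respect to the Gauss valuation. In (4), $\pi$ reduces to zero and $g$ does not. We obtain a nontrivial zero of $G$ over $k(T)(\lambda,\theta)$, and hence over $k(T)$. This contradicts Lemma 12. ∎

**Proof of Corollary 4.** Take $K=\mathbb Q$. Let $\zeta_i=\exp(\sqrt{p_i})$ for $1\le i\le d$, where $p_i$ is the $i$-th prime. These numbers are algebraically independent by the Lindemann–Weierstrass theorem. So $x_i\mapsto\zeta_i$ embeds the field (6) in ℝ. It identifies $K_1$ with $\mathbb Q(\boldsymbol\zeta)$, where

$$\boldsymbol\zeta=(\zeta_1^2,\zeta_2,\dots,\zeta_r).$$

Let $\mathbf x_e$ list the images of the affine coordinate functions of $Y_e$ on the chart $z_{1,1}=1$. Its entries are rational functions of $\zeta_1,\dots,\zeta_d$, computable from $e$. The field $\mathbb Q(\boldsymbol\zeta,\mathbf x_e)$ is $K_1(Y_e)$, of transcendence degree $h=d-r\ge1$ over $K_1$.

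If $e\in S$, this extension is purely transcendental. So $\mathbb K^o_{\boldsymbol\zeta}(\mathbf x_e)=h$ by [ZK, §2.1].

Conversely, suppose a program $\mathbf p\in\mathbb R^h$ outputs $\mathbf x_e$. The machine produces numbers only by field operations, so $K_1(\mathbf x_e)\subset K_1(\mathbf p)$. Comparing transcendence degrees shows that $K_1(\mathbf p)$ is purely transcendental over $K_1$. Thus $Y_e$ has a point over a purely transcendental extension of $K_1$, and hence over $K_1$. By Theorem 3, $e\in S$.

For $e\notin S$, the bounds (1) therefore give $\mathbb K^o_{\boldsymbol\zeta}(\mathbf x_e)=h+1$. ∎

## References

[BBPZ] C. Böhning, H.-C. Graf von Bothmer, A. Pirutka, Z. Zhang, *Stable irrationality of quartic hypersurfaces*, arXiv:2611.15702.

[BM] E. Bierstone, P. Milman, *Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant*, Invent. Math. 128 (1997).

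[CP] J.-L. Colliot-Thélène, A. Pirutka, *Hypersurfaces quartiques de dimension 3: non-rationalité stable*, Ann. Sci. ÉNS 49 (2016).

[Da] M. Davis, *Hilbert's tenth problem is unsolvable*, Amer. Math. Monthly 80 (1973).

[De] J. Denef, *The Diophantine problem for polynomial rings and fields of rational functions*, Trans. AMS 242 (1978).

[EGA] A. Grothendieck, *Éléments de géométrie algébrique IV₃*, Publ. Math. IHÉS 28 (1966).

[HPT] B. Hassett, A. Pirutka, Yu. Tschinkel, *Stable rationality of quadric surface bundles over surfaces*, Acta Math. 220 (2018).

[Ko] J. Kollár, *Specialization of zero cycles*, Publ. RIMS 40 (2004).

[KR] K. H. Kim, F. W. Roush, *Diophantine undecidability of ℂ(t₁,t₂)*, J. Algebra 150 (1992).

[KT] M. Kontsevich, Yu. Tschinkel, *Specialization of birational types*, Invent. Math. 217 (2019).

[La] T. Y. Lam, *Introduction to Quadratic Forms over Fields*, AMS, 2005.

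[MP] J. L. Montaña, L. M. Pardo, *On Kolmogorov complexity in the real Turing machine setting*, Inform. Process. Lett. 67 (1998).

[Mu] D. Mumford, *Abelian Varieties*, Oxford University Press, 1970.

[NO] J. Nicaise, J. C. Ottem, *Tropical degenerations and stable rationality*, Duke Math. J. 171 (2022).

[NS] J. Nicaise, E. Shinder, *The motivic nearby fiber and degeneration of stable rationality*, Invent. Math. 217 (2019).

[OVV] D. Orlov, A. Vishik, V. Voevodsky, *An exact sequence for $K^M_\ast/2$ with applications to quadratic forms*, Ann. of Math. 165 (2007).

[Po] B. Poonen, *Undecidable problems: a sampler*, arXiv:1204.0299.

[Sc] S. Schreieder, *Stably irrational hypersurfaces of small slopes*, J. AMS 32 (2019).

[Se] J.-P. Serre, *Galois Cohomology*, Springer, 1997.

[Su] Z.-W. Sun, *27 unknowns for Hilbert's tenth problem over the rationals*, arXiv:2610.20691.

[To] B. Totaro, *Hypersurfaces that are not stably rational*, J. AMS 29 (2016).

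[Tr] T. T. Truong, *Bounded birationality and isomorphism problems are computable*, arXiv:1801.00901.

[V] C. Voisin, *Unirational threefolds with no universal codimension 2 cycle*, Invent. Math. 201 (2015).

[ZK] M. Ziegler, W. M. Koolen, *Kolmogorov complexity theory over the reals*, arXiv:0802.2027.
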